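\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ass}[thm]{Assumption}
\numberwithin{equation}{section}
\newcommand{\TT}{\mathbb{T}_L}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}

\title[Spreading and mixing for the thin-film equation with thermal noise]{Spreading and mixing times for the thin-film equation with thermal noise}
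\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The one-dimensional stochastic thin-film equation with mobility exponent $n\in[0,3]$ and conservative space-time white noise is studied on a long periodic substrate. We prove that a drop of unit volume covers a substrate of length $\ell$ evenly after a time of order $\ell^{n-2}$ if $n<3$, and of order $\ell\log\ell$ in the no-slip case $n=3$, uniformly in the initial law. Hence the $t^{1/4}$ spreading law of Davidovitch, Moro and Stone does not describe the continuum equation at large scales. We also determine the order of the spectral gap and of the logarithmic Sobolev constant, up to a logarithm if $n=3$, and the order of the mixing time up to logarithms. The proof extracts from the Pr\'ekopa--Leindler inequality a bound on the pressure between film and substrate, which compensates for the degeneracy of the mobility.
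\end{abstract}
\maketitle

\section{Introduction}
The stochastic thin-film equation
\begin{equation}\label{STFE}
\partial_t u\,=\,-\partial_x(u^n\partial_x^3u)\,+\,\partial_x\bigl(\sqrt{2\vartheta u^n}\,\xi\bigr),
\end{equation}
with space-time white noise $\xi$, models the height $u\ge0$ of a viscous film at temperature $\vartheta$. The no-slip condition gives $n=3$, Navier slip gives $n=2$, and a Hele-Shaw cell gives $n=1$. The equation goes back to \cite{DMS,GMR}, and it was introduced in \cite{DMS} to predict how fast a drop spreads. Without noise, scaling suggests that a drop of volume $V$ reaches the width $\ell$ at the time $V^{-n}\ell^{n+4}$. For $n=3$ this is Tanner's law $\ell\sim t^{1/7}$. Balancing $\partial_tu$ against the noise gives the time $\vartheta^{-1}V^{2-n}\ell^{n+1}$, which is shorter once $\ell^3\gg V^2/\vartheta$. This led \cite{DMS} to the asymptotic law
\begin{equation}\label{DMSlaw}
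\ell\,\sim\,t^{1/4}\qquad(n=3),
\end{equation}
which is supported by simulations of discretized equations \cite{DMS,ZLLS}.

Most of the mathematical literature replaces $\xi$ by a spatially regular noise. Martingale solutions were then constructed in \cite{FG,GG} for $n=2$ and in \cite{DGGG} for nonlinear noise. Drops, that is, initial values without full support, were treated for $n\in[\frac83,3)$ by Dareiotis, Gess, Gnann and Sauerbrey \cite{DGGS}, who raise the question of their propagation speed; see also \cite{Sau,GK}. For white noise, \eqref{STFE} is a singular SPDE. Its Gibbs measure and Fokker--Planck equation were described in \cite{GGKO}, and stochastic estimates for non-degenerate mobilities were proved in \cite{GT}. Recently Gess, Otto and Sauerbrey \cite{GOS} constructed the dynamics with degenerate mobility by means of its Dirichlet form. To our knowledge, no rigorous result on the spreading rate or on the large-volume relaxation of this dynamics has been published.

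The aim of this article is to find the time which a drop needs to cover a substrate of length $\ell$. Up to logarithms, the time scale is $\vartheta^{-2}V^{4-n}\ell^{n-2}$. For $n=3$ it is linear in $\ell$, whereas \eqref{DMSlaw} requires a time of order $\ell^4$.

\subsection{Main result}
Consider \eqref{STFE} with volume $V$ on a torus of length $\ell$. The substitution
\begin{equation}\label{scaling}
u(t,x)=\bar u\,h(t/t_0,x/x_0),\qquad \bar u=V/\ell,\quad x_0=\bar u^2/\vartheta,\quad t_0=x_0^4/\bar u^n,
\end{equation}
turns it into the same equation with $\vartheta=1$ and mean height $1$ on $\TT=\RR/L\ZZ$, where
\[
L\,=\,\vartheta\ell^3/V^2 .
\]
We work in these units, in which Tanner's law corresponds to the time $L^4$ and \eqref{DMSlaw} to $L^3$.

\begin{ass}\label{Ass}
We have $n\in[0,3]$ and $L\ge L_0$, where $L_0\ge4$ is a sufficiently large constant depending only on $n$. We set
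\[
\tau=L^2\quad\text{if }n<3,\qquad\qquad \tau=L^2\log L\quad\text{if }n=3.
\]
\end{ass}

Let $\X=\{h\in C(\TT):\int h\,dx=L\}$. Let $\gamma$ be the law on $\X$ of $1+b-L^{-1}\int b\,dx$, where $b$ is a standard Brownian bridge on $[0,L]$. This Gaussian measure is translation invariant, and its formal density is $\exp(-\frac12\int(\partial_xh)^2dx)$. The Gibbs measure of the film is
\[
\nu=\gamma(\,\cdot\,|\,\K),\qquad \K=\{h\in\X:h\ge0\}.
\]
A \emph{cylinder function} has the form $F(h)=\Phi(\langle h,\varphi_1\rangle,\dots,\langle h,\varphi_k\rangle)$ with $\Phi\in C^1(\RR^k)$ and $\varphi_i\in C^\infty(\TT)$. We write $DF=\sum_i\partial_i\Phi\,\varphi_i$ and
\begin{equation}\label{form}
\E(F)\,=\,\int_\K\int_{\TT}h^n\,|\partial_xDF(h)|^2\,dx\,d\nu(h).
\end{equation}
This form is closable in $L^2(\nu)$. That is shown in \cite{GOS} for an interval, and Appendix \ref{App} contains a proof for the torus. The closure is a Dirichlet form with $\E(1)=0$. Let $(P_t)_{t\geq 0}$ be its symmetric Markov semigroup, extended to $L^1(\nu)$. We use the notion of solution from \cite{GGKO,GOS}.

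\begin{defi}\label{Def}
Let $f_0$ be a probability density with respect to $\nu$. The law at time $t$ of the solution $h_t$ to the thin-film equation with thermal noise and initial law $f_0\nu$ is $(P_tf_0)\,\nu$.
\end{defi}

The relaxation time $t_{\rm rel}$ is the best constant in $\Var_\nu(F)\le t_{\rm rel}\,\E(F)$. The mixing time $t_{\rm mix}$ is the infimum of all $t$ such that $\|P_tf_0-1\|_{L^1(\nu)}\le\frac12$ for every probability density $f_0$.

\begin{thm}\label{main}
Under Assumption \ref{Ass}, the following holds with constants $c,C>0$ which depend only on $n$.
\begin{enumerate}[label=(\roman*)]
\item\label{M1} For every probability density $f_0$ and every $t>0$,
\[
\log\|P_tf_0\|_{L^2(\nu)}^2\,\le\,CL\,(\tau/t)^7\,e^{-ct/\tau}.
\]
\item\label{M2} For every probability density $f_0$, every $\epsilon\in(0,1)$ and every $t\ge C\tau\log(2/\epsilon)$,
\[
\mathbb P\Bigl(\sup_{J}\Bigl|\int_Jh_t\,dx-|J|\Bigr|\ge\epsilon L\Bigr)\,\le\,Ce^{-c\epsilon^2L},
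\]
where the supremum is taken over all arcs $J\subset\TT$.
\item\label{M3} The logarithmic Sobolev inequality $\Ent_\nu(F^2)\le C\tau\,\E(F)$ holds on the domain of $\E$, and
\[
cL^2\le t_{\rm rel}\le C\tau,\qquad\qquad cL^2\le t_{\rm mix}\le C\tau\log L.
\]
\end{enumerate}
\end{thm}

Undoing \eqref{scaling} gives the following reformulation of \ref{M2}.

\begin{cor}\label{physical}
Let $\vartheta\ell^3\ge L_0V^2$ and
\[
T_\ell=\vartheta^{-2}V^{4-n}\ell^{n-2}\quad\text{if }n<3,\qquad T_\ell=\vartheta^{-2}V\ell\,\log(\vartheta\ell^3/V^2)\quad\text{if }n=3.
\]
For every absolutely continuous initial law, every $\epsilon\in(0,1)$ and every $t\ge CT_\ell\log(2/\epsilon)$, with probability at least $1-C\exp(-c\epsilon^2\vartheta\ell^3/V^2)$,
\[
\Bigl|\int_Ju(t,x)\,dx-\frac{|J|}{\ell}\,V\Bigr|\,\le\,\epsilon V\qquad\text{for all arcs }J.
\]
\end{cor}

\begin{rem}
Fix $V$ and $\vartheta$, and let $\ell\to\infty$.
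\begin{enumerate}[label=(\roman*)]
\item Let $n=3$. At a time of order $\ell\log\ell$, with probability tending to one, no arc of length $\ell/4$ contains half of the liquid. According to \eqref{DMSlaw}, the drop would have a width of order $(\ell\log\ell)^{1/4}$ at this time and would be far from feeling the size of the substrate.
\item For $n=2$, the time $T_\ell$ does not depend on $\ell$.
\item For $n<2$ we have $T_\ell\to0$. Thus at every fixed $t>0$, the largest volume in an arc of fixed length tends to zero in probability. In the limit of an infinite substrate, the drop is dispersed instantly.
\end{enumerate}
\end{rem}

\begin{rem}
No bound on $f_0$ is required, so the drop may initially be arbitrarily narrow and rest on an arbitrarily thin precursor film. More precisely, let $u_0$ be any non-negative measure of mass $L$, for instance one with compact support or a Dirac mass. By (G3) below, there are initial laws $f_0^{(k)}\nu$ which concentrate at $u_0$ in the weak topology of measures. By \ref{M1}, the densities $P_tf_0^{(k)}$ are bounded in $L^2(\nu)$ for each $t>0$. Every weak limit point is a probability density satisfying \ref{M1} and \ref{M2}. We do not claim that these limit points are unique.
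\end{rem}

\subsection{Outline of the proof}
Theorem \ref{main} is deduced from the Faber--Krahn inequality of Proposition \ref{FK}. Let $f=F^2$ have integral one. Since $\nu$ is log-concave, the entropy of $f$ can be bounded by the cost of moving the film linearly to a typical configuration. The volume crossing any point during this motion is at most $L$, which gives
\[
\Ent_\nu(f)\,\lesssim\,L+LG,\qquad G=\int\|\partial_xDf\|_{L^1(\TT)}\,d\nu.
\]
To compare $G$ with $\E(F)$, we must control the resistance $W(h)=\int h^{-n}dx$ of the film under the measure $f\nu$. This is the main difficulty, because for $n>2$ the entropy does not control $W$.

The key observation is that the motion also lifts the film off the substrate. The same inequality therefore bounds a boundary term, the pressure on the substrate, by $L+LG$. A one-dimensional argument converts this into the estimate
\begin{equation}\label{key}
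\int f\,|\{x:h(x)\le\delta\}|\,d\nu\,\lesssim\,\delta^3L\,(1+G)
\end{equation}
for an arbitrary density $f$. For $n<3$ we get $\int fW\,d\nu\lesssim L(1+G)$. Together with $G^2\le4\E(F)\int fW\,d\nu$, this closes the estimate and yields $G\lesssim1+L\E(F)$. For $n=3$, the bound on $W$ diverges logarithmically. We then work on the convex sets $\{h\ge\sigma\}$ and use the pressure again to show that little is lost. Finally, we refine the entropy bound in two ways. Concentration of $\nu$ treats entropies below $L$. A localized version of \eqref{key} gives a superlinear estimate for entropies above $L$, which removes the dependence on the initial law.

\subsection{Discussion of the result}
The exponent has the following heuristic explanation, which is not used in the proofs. A fluctuating interface at mean height $\rho$ above a hard wall has a free energy proportional to $\vartheta^2\rho^{-2}$ per unit length \cite{Hel,Fis}. This steric repulsion has the form of a van der Waals potential and suggests the large-scale equation
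\[
\partial_t\rho\,=\,\mathrm{const}\cdot\vartheta^2\,\partial_x(\rho^{n-4}\partial_x\rho).
\]
For $n=3$ this is the equation of a diffusive precursor film \cite{dG}, and for $n>2$ its scaling gives the width $t^{1/(n-2)}$. The repulsion originates on the length scale $\rho^2/\vartheta$, which eventually drops below any fixed mesh size. Our result therefore does not contradict the simulations of discretized models.

Two limitations should be stated. First, the lower bounds in Theorem \ref{main} \ref{M3} show that $L^2$ is the correct power for relaxation and for mixing from the worst initial law. They do not exclude that a particular drop flattens faster. Second, we do not know whether the factor $\log L$ in $\tau$ is needed for $n=3$.

Diffusive bounds on spectral gaps and logarithmic Sobolev constants are classical for conservative lattice systems, see \cite{LY,GOVW}. Conservative dynamics above a wall with constant mobility were studied in \cite{DZ}. Our proof borrows several ideas. The linearization of the Pr\'ekopa--Leindler inequality is due to Bobkov and Ledoux \cite{BL}. The principle that log-concavity and Gaussian concentration imply a logarithmic Sobolev inequality is due to Wang \cite{Wang} and Bobkov \cite{Bob}. The passage from Faber--Krahn inequalities to semigroup bounds follows \cite{Gri,BCLS}, and the Airy operator in Section \ref{S2} is familiar from \cite{FS}. The new ingredients are the estimate \eqref{key}, its localization, and their use to handle the degenerate mobility.

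\subsection{Notation}
We write $A\lesssim B$ if $A\le CB$. The constants $c,C$ may change from line to line and depend at most on $n$. For $\sigma\in[0,\frac14]$ we set
\[
\K_\sigma=\{h\in\X:h\ge\sigma\},\qquad \nu_\sigma[f]=\int_{\K_\sigma}f\,d\nu.
\]
We identify $\TT$ with $[0,L)$ and define, for $h,y\in C(\TT)$,
\[
U_h(x)=\int_0^xh\,dx',\qquad d(h,y)=\max_{0\le x\le L}|U_h(x)-U_y(x)|.
\]
Note that $d\le L$ on $\K\times\K$.

Let $\CC$ be the algebra of functions $f(h)=\Phi(\int U_h\,d\mu_1,\dots,\int U_h\,d\mu_k)$, where $\Phi\in C^1(\RR^k)$ and the $\mu_i$ are finite signed measures on $[0,L]$. Let $\CC_+$ consist of those $f\in\CC$ which are non-negative on $\K$. Given such a representation, $\nabla f(h)$ denotes the measure $\sum_i\partial_i\Phi\,\mu_i$. We write $|\nabla f|(I)$ for its variation on a set $I$, and $|\nabla f|$ for its total variation. Both $f$ and $|\nabla f|$ are bounded on $\K$. Every cylinder function $F$ belongs to $\CC$, with $\nabla F=-\partial_xDF\,dx$.

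\section{The Gibbs measure}\label{S2}
\subsection{Gaussian tools}
We use three standard properties of $\gamma$, see \cite{Bor,Bog}.
\begin{enumerate}[label=(G\arabic*)]
\item (Pr\'ekopa--Leindler inequality.) Let $s\in(0,1)$, and let $u,v,w\ge0$ be Borel functions on $\X$ with $w((1-s)x+sy)\ge u(x)^{1-s}v(y)^s$ for all $x,y\in\X$. Then
\[
\int w\,d\gamma\,\ge\,\Bigl(\int u\,d\gamma\Bigr)^{1-s}\Bigl(\int v\,d\gamma\Bigr)^s.
\]
Since $\K$ is convex, the same holds for $\nu$.
\item Let $\psi_1,\dots,\psi_M\ne0$ be smooth, with mean zero and disjoint supports. Under $\gamma$ we have $h=h^\perp+\sum_ia_i\psi_i$, where $h^\perp,a_1,\dots,a_M$ are independent and $a_i=-\langle h,\psi_i''\rangle/\|\psi_i'\|_{L^2}^2$ is a centered Gaussian of variance $\|\psi_i'\|_{L^2}^{-2}$.
\item For smooth $y\in\X$ and $\theta\in(0,1]$,
\[
\gamma(\|h-y\|_\infty\le\theta)\,\ge\,\exp\bigl(-\tfrac12\|y'\|_{L^2}^2-CL\theta^{-2}\bigr).
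\]
This combines the Cameron--Martin formula with the small ball estimate for the Brownian bridge.
\end{enumerate}
If $S\subsetneq\TT$ is closed and non-empty, then (G2) with a function $\psi$ equal to $1$ on $S$ shows that the law of $\min_Sh$ has no atoms. Covering $\TT$ by two arcs gives the same for $\min_{\TT}h$.

\subsection{Concentration of the volume}
\begin{prop}\label{conc}
For all $R>0$ we have $\nu(d(h,1)\ge R)\le Ce^{-cR^2/L}$.
\end{prop}
\begin{proof}
We first remove the volume constraint. Let $\bar\gamma$ be the image of $\gamma\otimes da$ under $(h,a)\mapsto h-1+a$, $a\in\RR$. This is the law of a Brownian bridge whose common initial and final value is distributed according to Lebesgue measure.

For $\lambda>0$, let $A_\lambda=-\frac12\partial_z^2+\lambda z$ on $L^2(0,\infty)$ with Dirichlet boundary condition. Its eigenvalues are $\lambda^{2/3}e_k$, where $0<e_1<e_2<\dots$ are multiples of the zeros of the Airy function and grow like $k^{2/3}$. Set $\Xi(\lambda)=\sum_k\exp(-L\lambda^{2/3}e_k)$. For an arc $I$, the Feynman--Kac formula and H\"older's inequality for traces give
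\begin{align*}
\frac1{\sqrt{2\pi L}}\int_{\{h\ge0\}}\exp\Bigl(-\lambda'\int_Ih-\lambda\int_{\TT\setminus I}h\Bigr)d\bar\gamma
&=\operatorname{Tr}\bigl(e^{-|I|A_{\lambda'}}e^{-(L-|I|)A_\lambda}\bigr)\\
&\le\Xi(\lambda')^{|I|/L}\,\Xi(\lambda)^{1-|I|/L},
\end{align*}
with equality if $\lambda'=\lambda$. As $L\to\infty$, the function $L^{-1}\log\Xi$ converges to $-e_1\lambda^{2/3}$ in $C^2_{\rm loc}(0,\infty)$. So for $L\ge L_0$ we can choose $\lambda$, in a fixed compact subset of $(0,\infty)$, with $(\log\Xi)'(\lambda)=-L$.

Let $\mu$ be the probability measure proportional to $\one_{\{h\ge0\}}e^{-\lambda\int h}\,\bar\gamma$. The mean height has expectation $1$ under $\mu$. Taylor's formula gives
\[
\log\int\exp\Bigl(s\int_I(h-1)\Bigr)d\mu\,\le\,\frac{|I|}{L}\bigl(\log\Xi(\lambda-s)-\log\Xi(\lambda)-sL\bigr)\,\le\,Cs^2|I|
\]
for $|s|\le\lambda/2$. Hence
\begin{equation}\label{arc}
\mu\Bigl(\Bigl|\int_I(h-1)\Bigr|\ge t\Bigr)\le2e^{-ct^2/|I|},\qquad 0\le t\le|I|.
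\end{equation}

Let $\sqrt L\le R\le L$, and let $k_0$ be minimal with $2^{-k_0}L\le R/2$. Suppose that $|\int_I(h-1)|\le2^{-k/4}R/20$ for all dyadic arcs $I$ of length $2^{-k}L$, $0\le k\le k_0$. Then $|U_h(x)-x|<R/2$ at the dyadic points of generation $k_0$. Since $U_h$ is non-decreasing, $d(h,1)<R$ follows. All these arcs are longer than $R/4$, so \eqref{arc} applies and gives
\begin{equation}\label{gc}
\mu(d(h,1)\ge R)\le\sum_{k\ge0}2^{k+1}\exp(-c\,2^{k/2}R^2/L)\le Ce^{-cR^2/L}.
\end{equation}

To return to $\nu$, write $\mu=\int\mu_a\,da$, where $\mu_a$ is carried by the functions of mean $a$. Let $p(a)$ be the total mass of $\mu_a$, so that $\nu=\mu_1/p(1)$. By (G1), $p$ is a log-concave probability density. Its barycenter is $1$, and therefore $\sup p\le e\,p(1)$ by \cite{Fra}. Consider
\[
A=\{d(h,1)\ge R\},\qquad B=\{d(h,1)\le R/2\},\qquad A'=\{d(h,1)\ge R/4\}.
\]
Then $\frac12A+\frac12B\subset A'$, and (G1) gives
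\[
\mu_{(1+a)/2}(A')\,\ge\,\mu_1(A)^{1/2}\mu_a(B)^{1/2}\,\ge\,(\nu(A)/e)^{1/2}\,\mu_a(B).
\]
Integration in $a$ yields $\nu(A)\le4e\,\mu(A')^2/\mu(B)^2$. By \eqref{gc}, this proves the claim for $C\sqrt L\le R\le L$. The remaining values of $R$ are trivial.
\end{proof}

\section{The pressure on the substrate}
In this section $\sigma\in[0,\frac14]$ and $f\in\CC_+$. For a closed set $S\subset\TT$, the pressure which the film exerts on a substrate at height $\sigma$ is
\[
\pi_\sigma(f,S)\,=\,\limsup_{s\searrow0}\,s^{-1}\,\nu_\sigma\bigl[f\,\one_{\{\min_Sh<\sigma+s\}}\bigr].
\]

\subsection{Application of the Pr\'ekopa--Leindler inequality}
\begin{lemma}\label{PL}
Assume $m=\nu_\sigma[f]>0$. Let $B\subset\K_\sigma$ be a Borel set with $\nu(B)>0$. Let $S\subset\TT$ be closed, possibly empty, and let $b>0$ be such that $y\ge\sigma+b$ on $S$ for all $y\in B$. Then
\[
\nu_\sigma\bigl[f\log(f/m)\bigr]+b\,\pi_\sigma(f,S)\,\le\,m\log\frac1{\nu(B)}+\nu_\sigma[T],
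\]
where $T(h)=\sup_{y\in B}\bigl|\int(U_h-U_y)\,d\nabla f(h)\bigr|$.
\end{lemma}
\begin{proof}
The function $T$ is lower semicontinuous and bounded on $\K$. Let $x\in\K_\sigma$, $y\in B$ and $z=(1-s)x+sy$. Then $z\in\K_\sigma$, $z\ge\sigma+sb$ on $S$, and $U_x-U_z=\frac s{1-s}(U_z-U_y)$. By Taylor's formula,
\[
f(x)\le f(z)+sT(z)+s\,e(s),
\]
where $0\le e(s)\to0$ as $s\searrow0$ and $e$ does not depend on $x,y$. Thus (G1) applies to
\[
u=\one_{\K_\sigma}f^{1/(1-s)},\qquad v=\one_B,\qquad w=\one_{\K_\sigma}\one_{\{\min_Sh\ge\sigma+sb\}}\bigl(f+sT+s\,e(s)\bigr).
\]
We obtain
\[
\nu_\sigma\bigl[f^{1/(1-s)}\bigr]^{1-s}\nu(B)^s\,\le\,m-\nu_\sigma\bigl[f\one_{\{\min_Sh<\sigma+sb\}}\bigr]+s\,\nu_\sigma[T]+s\,e(s).
\]
The left-hand side equals $m+s\bigl(\nu_\sigma[f\log(f/m)]+m\log\nu(B)\bigr)+o(s)$. Subtract $m$, divide by $s$ and let $s\searrow0$.
\end{proof}

For the rest of this section, let $N\in\NN$ and let $I$ be an arc of length $L/N$. Let $I^*$ be the concentric closed arc of length $\min\{3L/N,L\}$. We abbreviate
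\[
\Theta\,=\,\frac LN\,\nu_\sigma\bigl[N^3f+|\nabla f|\bigr].
\]

\begin{lemma}\label{pressure}
We have $\pi_\sigma(f,I^*)\lesssim\Theta$.
\end{lemma}
\begin{proof}
We may assume $m=\nu_\sigma[f]>0$. Choose a smooth $\zeta\ge0$ with $\int\zeta=1$, with $\zeta\gtrsim N/L$ on $I^*$, and with $\|\zeta'\|_{L^2}^2\lesssim(N/L)^3$. Put $y_*=\frac34+\frac L4\zeta$ and $B=\{y\in\X:\|y-y_*\|_\infty\le\frac14\}$. Then $B\subset\K_\sigma$, and every $y\in B$ satisfies $y\ge\sigma+cN$ on $I^*$. By (G3),
\[
\log(1/\nu(B))\lesssim N^3/L+L\lesssim N^3L.
\]
Apply Lemma \ref{PL} with $S=I^*$ and $b=cN$. The entropy term is non-negative by Jensen's inequality, and $T\le L|\nabla f|$.
\end{proof}

\subsection{The thin parts of the film}
We now disintegrate $\gamma$ along lines. Let $\psi\ne0$ be smooth, of mean zero, and supported in a closed set $S\subsetneq\TT$. Write $h=h^\perp+a\psi$ as in (G2). Let $\gamma^\perp$ be the law of $h^\perp$ and $q$ the density of $a$. For fixed $h^\perp$, the set $\{a:h\in\K_\sigma\}$ is empty or a compact interval $[a_-,a_+]$, and we regard $f$ as a function of $a$ on it. Define
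\[
\beta(h^\perp)=(fq)(a_-)+(fq)(a_+)
\]
if this interval has positive length, and $\beta(h^\perp)=0$ otherwise. Finally, let $A_s(S)$ be the set of all $h$ with $\min h<\sigma+s$ whose minimum points all lie in $S$.

\begin{lemma}\label{lines}
We have
\[
\frac1{\gamma(\K)}\int\beta\,d\gamma^\perp\,\le\,\|\psi\|_\infty\liminf_{s\searrow0}\,s^{-1}\,\nu_\sigma\bigl[f\one_{A_s(S)}\bigr].
\]
\end{lemma}
\begin{proof}
Let $S'$ be the closure of $\TT\setminus S$. On $S'$ we have $h=h^\perp$, and $\min_{S'}h\ne\sigma$ almost surely. Hence $\min_{S'}h^\perp>\sigma$ for almost every $h^\perp$ with $a_-<a_+$. Fix such an $h^\perp$. At $a=a_\pm$ we have $\min h=\sigma$. For small $s$, every $a\in[a_-,a_+]$ at distance less than $s/\|\psi\|_\infty$ from an endpoint therefore gives $h\in A_s(S)$. Consequently,
\[
\liminf_{s\searrow0}s^{-1}\int_{a_-}^{a_+}\one_{A_s(S)}fq\,da\,\ge\,\beta/\|\psi\|_\infty.
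\]
Fatou's lemma finishes the proof.
\end{proof}

\begin{lemma}\label{oneD}
Let $\kappa>0$, and let $q(a)$ be a positive multiple of $e^{-\kappa a^2/2}$. Let $a_0\le a_-<a_+$, and let $g\in C^1([a_-,a_+])$ be non-negative. Then
\[
\int_{\{a\le a_0+1\}}gq\,da\,\le\,\frac1{16}\int_{\{a\le a_0+2\}}gq\,da+C_\kappa\Bigl((gq)(a_-)+(gq)(a_+)+\int|g'|q\,da\Bigr),
\]
where all integrals are restricted to $[a_-,a_+]$ and $C_\kappa$ depends only on $\kappa$.
\end{lemma}
\begin{proof}
Fix $A\ge2$ with $e^{\kappa(A-3/2)}\ge16$, and let $a\in[a_-,a_+]$ satisfy $a\le a_0+1$.

If $a_0\ge-A$, then $q(a)\le e^{\kappa A}q(a')$ for all $a'\in[a_-,a]$. Hence
\[
(gq)(a)\le e^{\kappa A}\Bigl((gq)(a_-)+\int|g'|q\Bigr).
\]
If $a_0<-A$, then $q$ increases on $[a_0,a_0+2]$ and $q(a+1)\ge16q(a)$. Comparing $g(a)$ with $g(\min\{a+1,a_+\})$ gives
\[
(gq)(a)\le\tfrac1{16}(gq)(a+1)\one_{\{a+1\le a_+\}}+(gq)(a_+)+\int|g'|q.
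\]
In both cases we integrate over $a$, which ranges over an interval of length at most one.
\end{proof}

\begin{prop}\label{thin}
For every $\delta>0$,
\[
p(\delta):=\nu_\sigma\bigl[f\,|\{x\in I:h(x)\le\sigma+\delta\}|\bigr]\,\lesssim\,\delta^3\,\Theta.
\]
\end{prop}
\begin{proof}
If $\delta\ge N^{-1/2}$, then $p(\delta)\le\frac LN\nu_\sigma[f]\le\delta^3\Theta$. So let $\delta<N^{-1/2}$. Fix $\psi_0\in C_c^\infty(-1,1)$ with mean zero, $\psi_0(0)=1$ and $|\psi_0|\le1$. For $x\in I$ set
\[
\psi=\delta\,\psi_0\bigl((\cdot-x)/\delta^2\bigr),\qquad S_x=[x-\delta^2,x+\delta^2]\subset I^*.
\]
Then $\|\psi'\|_{L^2}^2=\|\psi_0'\|_{L^2}^2=:\kappa$ is independent of $\delta$. Moreover, $\|\psi\|_\infty=\delta$ and $\|U_\psi\|_\infty\le2\delta^3$. Along a line $h=h^\perp+a\psi$ we have $h(x)=\sigma+\delta(a-a_0)$ for some $a_0\le a_-$, and $|\partial_af|\le2\delta^3|\nabla f|$.

Apply Lemma \ref{oneD} on each line, and integrate over $h^\perp$ and $x\in I$. By Lemma \ref{lines} and Fatou's lemma,
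\[
p(\delta)\le\tfrac1{16}\,p(2\delta)+C\delta\liminf_{s\searrow0}s^{-1}\nu_\sigma\Bigl[f\int_I\one_{A_s(S_x)}dx\Bigr]+C\delta^3\frac LN\,\nu_\sigma[|\nabla f|].
\]
If $h\in A_s(S_x)$, then $x$ lies within distance $\delta^2$ of any given minimum point of $h$. Therefore
\[
\int_I\one_{A_s(S_x)}dx\le2\delta^2\,\one_{\{\min_{I^*}h<\sigma+s\}}.
\]
Lemma \ref{pressure} now gives $p(\delta)\le\frac1{16}p(2\delta)+C_1\delta^3\Theta$. Let $C_0=\max\{1,2C_1\}$. If $p(2\delta)\le C_0(2\delta)^3\Theta$, it follows that $p(\delta)\le C_0\delta^3\Theta$. The claim follows by induction over dyadic ranges of $\delta$.
\end{proof}

We define
\[
W_I(h)=\int_Ih^{-n}dx,\qquad\qquad\omega(\sigma)=\begin{cases}1,&n<3,\\ \log(1/\sigma),&n=3.\end{cases}
\]

\begin{cor}\label{resistance}
For $\sigma\in(0,\frac14]$ we have
\[
\nu_\sigma[fW_I]\,\lesssim\,\omega(\sigma)\,\frac LN\,\nu_\sigma\bigl[N^3f+|\nabla f|\bigr].
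\]
\end{cor}
\begin{proof}
On $\K_\sigma$ we have $h^{-n}\le1+n\int_\sigma^1\one_{\{h\le\sigma+\delta\}}\delta^{-n-1}d\delta$. Apply Proposition \ref{thin} and use $\int_\sigma^1\delta^{2-n}d\delta\lesssim\omega(\sigma)$.
\end{proof}

\section{A Faber--Krahn inequality}
Throughout this section, $F$ is a cylinder function with $\|F\|_{L^2(\nu)}=1$. For $\sigma\in(0,\frac14]$ we write
\[
f=F^2,\qquad Y_\sigma=\omega(\sigma)\,L\,\E(F).
\]
The mobility enters through the Cauchy--Schwarz inequality on an arc $I$,
\begin{equation}\label{CS}
|\nabla f|(I)\,\le\,2\,(fW_I)^{1/2}\Bigl(\int_Ih^n|\partial_xDF|^2dx\Bigr)^{1/2}.
\end{equation}

\subsection{Gradient estimates}
\begin{lemma}\label{grad}
Let $\phi\in\CC$ satisfy $1\le\phi\le\bar\phi$ and $|\nabla\phi|\le1$ on $\K$, for a number $\bar\phi$. Then
\[
\nu_\sigma[\phi|\nabla f|]\,\lesssim\,\bigl(Y_\sigma\,\nu_\sigma[f\phi^2]\bigr)^{1/2}+\bar\phi\,Y_\sigma.
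\]
In particular, $\nu_\sigma[|\nabla f|]\lesssim1+Y_\sigma$.
\end{lemma}
\begin{proof}
Denote the left-hand side, which is finite, by $G$. We have $|\nabla(f\phi^2)|\le\bar\phi\,\phi|\nabla f|+2f\phi^2$. Use \eqref{CS} and then Corollary \ref{resistance} for $f\phi^2$ with $N=1$. This gives
\[
G^2\le4\,\E(F)\,\nu_\sigma[f\phi^2W_{\TT}]\lesssim Y_\sigma\bigl(\nu_\sigma[f\phi^2]+\bar\phi\,G\bigr),
\]
and the claim follows.
\end{proof}

\begin{lemma}\label{layer}
We have $\int_{\K\setminus\K_\sigma}f\,d\nu\lesssim\sigma L(1+Y_\sigma)$.
\end{lemma}
\begin{proof}
Since $\min h$ has no atoms, the left-hand side is continuous in $\sigma$ and vanishes at $\sigma=0$. Its upper right Dini derivative at $\sigma'\in(0,\frac14]$ is $\pi_{\sigma'}(f,\TT)$. By Lemmas \ref{pressure} and \ref{grad}, this is at most $CL(1+Y_{\sigma'})$. Integrate in $\sigma'$ and use $\int_0^\sigma\omega\le2\sigma\omega(\sigma)$.
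\end{proof}

From now on we fix
\[
\sigma=\bigl(L(2+\E(F))\bigr)^{-4},\qquad Y=Y_\sigma,\qquad m=\nu_\sigma[f],\qquad\mathsf H=\nu_\sigma[f\log(f/m)].
\]
Then $\sigma\le L^{-4}$ and $\sigma L(1+Y)\le\sigma^{1/2}\log(1/\sigma)$. Apply Lemma \ref{layer} to $F$ and to the constant function $1$. For $L_0$ large, we obtain
\begin{equation}\label{most}
0.99\le m\le1,\qquad\qquad\nu(\K_\sigma)\ge0.99.
\end{equation}

\subsection{Entropy estimates}
\begin{lemma}\label{small}
We have $\mathsf H\le0.15+CLY$.
\end{lemma}
\begin{proof}
By Proposition \ref{conc} and \eqref{most}, there is $R\lesssim\sqrt L$ such that $B=\{y\in\K_\sigma:d(y,1)\le R\}$ has $\nu(B)\ge0.98$. Define
\[
\phi(h)=R+1+\log\sum_{i=0}^{\lfloor L\rfloor}2\cosh(U_h(i)-i).
\]
Then $\phi\in\CC$ and $|\nabla\phi|\le1$. As $U_h$ is non-decreasing for $h\in\K$, we have
\[
R+d(h,1)\le\phi(h)\lesssim\sqrt L+d(h,1)\lesssim L\qquad\text{on }\K.
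\]
In particular, $T\le\phi|\nabla f|$ in Lemma \ref{PL}. Together with Lemma \ref{grad}, this gives
\[
\mathsf H\le0.03+C\bigl(Y\nu_\sigma[f\phi^2]\bigr)^{1/2}+CLY.
\]
By Proposition \ref{conc}, $\int e^{c\phi^2/L}d\nu\le C$ for small $c$. The entropy inequality therefore yields
\[
\frac cL\,\nu_\sigma[f\phi^2]\le\mathsf H+m\log\int e^{c\phi^2/L}d\nu\le\mathsf H+C.
\]
By Young's inequality, $\mathsf H\le0.03+0.1(\mathsf H+1)+CLY$, and the claim follows.
\end{proof}

For large entropies we gain a power of $Y$. We do so by moving the film only to a nearby configuration.

\begin{lemma}\label{large}
We have $\mathsf H\lesssim L(1+Y)^{6/7}$.
\end{lemma}
\begin{proof}
Let $N\ge2$, $r=L/N$, $I_j=[(j-1)r,jr]$ and $M_j(h)=\int_{I_j}h$ for $1\le j\le N$. We first show
\begin{equation}\label{loc}
\mathsf H\,\lesssim\,LN^3+\sum_j\nu_\sigma\bigl[(M_j+r)\,|\nabla f|(I_j)\bigr].
\end{equation}

\emph{A partition of unity.} Take $0\le\eta\in C_c^\infty(-1,1)$ with $\sum_{i\in\ZZ}\eta(\cdot-i)=1$, and put
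\[
\chi_k(h)=\prod_{j=1}^{N-1}\eta\bigl(U_h(jr)/r-k_j\bigr),\qquad k\in\ZZ^{N-1}.
\]
These functions belong to $\CC_+$ and sum to one. Only finitely many do not vanish identically on $\K_\sigma$, and at most $2^{N}$ are non-zero at any given $h$. The measure $\nabla\chi_k$ is carried by the grid points $jr$ and vanishes where $\chi_k$ does. Moreover, $\sum_k|\nabla\chi_k|\lesssim N/r$.

\emph{The targets.} For each $k$ with $m_k:=\nu_\sigma[f\chi_k]>0$, choose $h_k\in\K_\sigma$ with $\chi_k(h_k)>0$. Let $\zeta_j\ge0$ be smooth and supported in $I_j$, with $\int\zeta_j=1$ and $\|\zeta_j'\|_{L^2}^2\lesssim r^{-3}$. Define
\[
y_k=\frac1N+\Bigl(1-\frac1N\Bigr)\Bigl(\sigma+\sum_j\bigl(M_j(h_k)-\sigma r\bigr)\zeta_j\Bigr),\qquad B_k=\Bigl\{y\in\X:\|y-y_k\|_\infty\le\frac1{2N}\Bigr\}.
\]
Then $y_k\in\X$ and $y_k\ge\sigma+\frac3{4N}$, so $B_k\subset\K_\sigma$. Also $\|y_k'\|_{L^2}^2\lesssim L^2r^{-3}=N^3/L$. By (G3), $\log(1/\nu(B_k))\lesssim LN^3$.

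Let $y\in B_k$, and let $h\in\K_\sigma$ satisfy $\chi_k(h)>0$. At every grid point,
\[
|U_h-U_y|\le|U_h-U_{h_k}|+|U_{h_k}-U_{y_k}|+|U_{y_k}-U_y|\le2r+r+\tfrac r2\le4r.
\]
Since $U_h$ and $U_y$ are non-decreasing, it follows that $|U_h-U_y|\le M_j(h)+4r$ on $I_j$. So Lemma \ref{PL}, applied to $f\chi_k$ and $B_k$, gives
\[
\nu_\sigma\Bigl[f\chi_k\log\frac{f\chi_k}{m_k}\Bigr]\le Cm_kLN^3+\nu_\sigma\Bigl[\chi_k\sum_j(M_j+4r)|\nabla f|(I_j)+4rf|\nabla\chi_k|\Bigr].
\]
We sum over $k$. As $m_k\le m\le1$ and $\sum_k\chi_k\log\chi_k\ge-N\log2$, the sum of the left-hand sides is at least $\mathsf H-N\log2$. This proves \eqref{loc}.

\emph{The weighted resistance.} We have $M_j+r\le2L$, $\sum_j(M_j+r)=2L$ and $|\nabla M_j|\le2$. Apply Corollary \ref{resistance} to $f(M_j+r)$ on $I_j$, and then Lemma \ref{grad}. This gives
\begin{align*}
\sum_j\nu_\sigma\bigl[f(M_j+r)^2W_{I_j}\bigr]&\lesssim L\,\omega(\sigma)\frac LN\,\nu_\sigma\bigl[LN^3f+L|\nabla f|+Nf\bigr]\\
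&\lesssim\omega(\sigma)\frac{L^3}N\,(N^3+Y).
\end{align*}
We insert \eqref{CS} into \eqref{loc} and use the Cauchy--Schwarz inequality in $j$ and $h$ to obtain
\[
\mathsf H\,\lesssim\,LN^3+L\Bigl(\frac{Y(N^3+Y)}N\Bigr)^{1/2}.
\]
The choice $N=\lceil2(1+Y)^{2/7}\rceil$ finishes the proof.
\end{proof}

\begin{prop}\label{FK}
Let $H\ge\log2$, and let $F$ be a cylinder function with $\nu(F\ne0)\le e^{-H}$. Then
\[
\E(F)\,\gtrsim\,\frac H\tau\Bigl(1+\frac HL\Bigr)^{1/7}\|F\|_{L^2(\nu)}^2.
\]
\end{prop}
\begin{proof}
Normalize $\|F\|_{L^2(\nu)}=1$ and set $Z=\tau\E(F)/L$. Jensen's inequality and \eqref{most} give $\mathsf H\ge mH\ge0.99H$. Since $0.15\le H/4$, Lemmas \ref{small} and \ref{large} imply
\[
H\lesssim L\min\{Y,(1+Y)^{6/7}\}.
\]
If $n<3$, then $Y=Z$. If $n=3$, then $\omega(\sigma)\lesssim\log L\cdot\log(2+Z)$, because $\E(F)\le Z$. In both cases $Y\lesssim Z\log(2+Z)$. Treating $Z\le1$ and $Z>1$ separately, we find $H\lesssim L\min\{Z,Z^{7/8}\}$. Hence $Z\gtrsim\max\{H/L,(H/L)^{8/7}\}$, which is the claim.
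\end{proof}

\section{Proof of the main result}
In this section $\|\cdot\|_p$ is the norm of $L^p(\nu)$.

\subsection{Upper bounds}
For $u\in L^2(\nu)\setminus\{0\}$, let $\mathsf K(u)=\log(\|u\|_2^2/\|u\|_1^2)\ge0$.

\begin{lemma}\label{Nash}
Every $u\ne0$ in the domain of $\E$ satisfies $\Var_\nu(u)\lesssim\tau\E(u)$ and
\begin{equation}\label{NashEq}
\E(u)\,\gtrsim\,\frac{\mathsf K(u)}\tau\Bigl(1+\frac{\mathsf K(u)}L\Bigr)^{1/7}\|u\|_2^2.
\end{equation}
\end{lemma}
\begin{proof}
By density, it suffices to consider cylinder functions. Let $u_*$ be a median of $u$. Apply Proposition \ref{FK} with $H=\log2$ to $\Psi(\pm(u-u_*))$, where $\Psi\in C^1(\RR)$ vanishes on $(-\infty,0]$ and $0\le\Psi'\le1$. Letting $\Psi$ tend to the positive part gives $\|u-u_*\|_2^2\lesssim\tau\E(u)$, and hence the first claim.

Write $\mathsf K=\mathsf K(u)$. Since $\Var_\nu(u)\ge(1-e^{-\mathsf K})\|u\|_2^2$, the first claim implies \eqref{NashEq} if $\mathsf K\le\log64$. Otherwise, normalize $\|u\|_1=1$ and put $a=e^{\mathsf K}/8$. Choose $\Psi\in C^1(\RR)$ with $|\Psi'|\le1$, $\Psi=0$ on $[-a,a]$ and $\Psi(z)\ge(|z|-2a)_+$. Then $F=\Psi(u)$ satisfies
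\[
\E(F)\le\E(u),\qquad\|F\|_2^2\ge\|u\|_2^2-4a=\tfrac12\|u\|_2^2,\qquad\nu(F\ne0)\le8e^{-\mathsf K}\le e^{-\mathsf K/2}.
\]
Proposition \ref{FK} with $H=\mathsf K/2$ gives \eqref{NashEq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} \ref{M1}, \ref{M2} and of the upper bounds in \ref{M3}]
Assume first that $f_0\in L^2(\nu)$, and let $k(t)=L^{-1}\log\|P_tf_0\|_2^2\ge0$. We have $\|P_tf_0\|_1=1$ and $\frac d{dt}\|P_tf_0\|_2^2=-2\E(P_tf_0)$ for $t>0$. So \eqref{NashEq} gives
\[
k'\,\le\,-\frac c\tau\,k\,(1+k)^{1/7}.
\]
From $k'\le-ck^{8/7}/\tau$ we get $k(t/2)\lesssim(\tau/t)^7$. From $k'\le-ck/\tau$ we get $k(t)\le k(t/2)e^{-ct/(2\tau)}$. This proves \ref{M1} for $f_0\in L^2(\nu)$. The general case follows by approximation in $L^1(\nu)$ and Fatou's lemma.

The event in \ref{M2} is contained in $A=\{d(h,1)\ge\epsilon L/2\}$. By Proposition \ref{conc},
\[
\int_AP_tf_0\,d\nu\le\|P_tf_0\|_2\,\nu(A)^{1/2}\le C\exp\bigl(\tfrac12Lk(t)-c_1\epsilon^2L\bigr).
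\]
By \ref{M1}, we have $k(t)\le c_1\epsilon^2$ for $t\ge C\tau\log(2/\epsilon)$. This proves \ref{M2}.

The bound on $t_{\rm rel}$ is part of Lemma \ref{Nash}. The bound on $t_{\rm mix}$ follows from \ref{M1} and $\|P_tf_0-1\|_1^2\le e^{Lk(t)}-1$.

For the logarithmic Sobolev inequality, let $\|F\|_2=1$ and $F_j=\min\{(|F|-2^j)_+,2^j\}$ for $j\ge1$. Then $\nu(F_j\ne0)\le4^{-j}$, so that $\mathsf K(F_j)\ge j\log4$ unless $F_j=0$. Since $\sum_j\E(F_j)\le\E(F)$, inequality \eqref{NashEq} yields
\[
\Ent_\nu(F^2)\lesssim1+\sum_{j\ge1}j\,4^j\,\nu(|F|\ge2^{j+1})\lesssim\|F\|_2^2+\tau\E(F).
\]
By homogeneity, the resulting bound holds for all $F$. We apply it to $\bar F=F-\int F\,d\nu$. Rothaus' inequality $\Ent_\nu(F^2)\le\Ent_\nu(\bar F^2)+2\Var_\nu(F)$, see \cite[Lemma 5.1.4]{BGL}, and the bound on $t_{\rm rel}$ finish the proof.
\end{proof}

\subsection{Lower bounds}
\begin{proof}[Proof of the lower bounds in Theorem \ref{main} \ref{M3}]
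Let $F(h)=\langle h,\varphi\rangle$ with $\varphi(x)=\cos(2\pi x/L)$. Under $\nu$, the variable $h(x)$ is non-negative and log-concave. By translation invariance, it has mean one. Its third moment is therefore bounded by a universal constant \cite{Bor}, and thus
\[
\E(F)\lesssim L^{-2}\int_\K\int_{\TT}h^n\,dx\,d\nu\lesssim L^{-1}.
\]

We claim that $\Var_\nu(F)\gtrsim L$. Fix a non-zero $\zeta\in C_c^\infty(-\frac13,\frac13)$ with $0\le\zeta\le1$. For $1\le i\le M=\lfloor L/8\rfloor$, let
\[
\psi_i=\zeta(\cdot-i)-\zeta(\cdot-i-L/2).
\]
These functions have mean zero and disjoint supports $S_i$, and $\langle\psi_i,\varphi\rangle\gtrsim1$. Decompose $h=h^\perp+\sum_ia_i\psi_i$ as in (G2). Given $h^\perp$, the constraint $h\ge0$ restricts each $a_i$ separately to an interval. So the $a_i$ are conditionally independent under $\nu$. The conditional density $q_i$ of $a_i$ is a fixed centered Gaussian density, restricted to that interval and normalized. Let $\beta_i$ be the sum of the values of $q_i$ at the two endpoints.

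We have $\sup q_i\lesssim1+\beta_i$. Indeed, the maximum is attained at an endpoint or at $0$. In the second case, either the interval contains $[0,1]$ or its right endpoint lies in $[0,1]$. A random variable with density bounded by $K$ has variance at least $1/(12K^2)$. By Jensen's inequality,
\[
\Var_\nu(F)\gtrsim\sum_i\int(1+\beta_i)^{-2}d\nu\ge M\Bigl(1+\frac1M\sum_i\int\beta_i\,d\nu\Bigr)^{-2}.
\]
Now use Lemma \ref{lines} with $f=1$, $\sigma=0$ and $\psi=\psi_i$. Its left-hand side equals $\int\beta_i\,d\nu$. The events $A_s(S_i)$ are disjoint, so Lemma \ref{pressure} gives
\[
\sum_i\int\beta_i\,d\nu\le\pi_0(1,\TT)\lesssim L.
\]
This proves the claim, and hence $t_{\rm rel}\ge\Var_\nu(F)/\E(F)\gtrsim L^2$.

Finally, let $\Pi u=\int u\,d\nu$. By the spectral theorem, the symmetry of $P_t-\Pi$ and the Riesz--Thorin theorem,
\[
e^{-t/t_{\rm rel}}=\|P_t-\Pi\|_{L^2\to L^2}\le\|P_t-\Pi\|_{L^1\to L^1}=\sup_{f_0}\|P_tf_0-1\|_1,
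\]
where $f_0$ ranges over all probability densities. Therefore $t_{\rm mix}\ge t_{\rm rel}\log2$.
\end{proof}

\appendix
\section{Closability of the form}\label{App}
Let $F_k$ be cylinder functions with $F_k\to0$ in $L^2(\nu)$ and $\partial_xDF_k\to g$ in $L^2(h^n\,dx\,d\nu)$. We have to show that $g=0$. Let $j\in C^\infty(\TT)$ and $\psi=-j'$. Let $\chi(h)=\tilde F(h)\eta(\min h)$, where $\tilde F$ is a cylinder function and $\eta$ is a bounded Lipschitz function which vanishes on $(-\infty,\sigma]$ for some $\sigma>0$. The function $\chi$ is Lipschitz along the lines in direction $\psi$ and vanishes outside $\K_\sigma$. By (G2) and integration by parts on these lines,
\[
\int\chi\,\langle\partial_xDF_k,j\rangle\,d\nu\,=\,-\int F_k\bigl(\chi\,\langle h,\psi''\rangle+\partial_\psi\chi\bigr)d\nu\,\longrightarrow\,0.
\]
Since $h^n\ge\sigma^n$ where $\chi\ne0$, the left-hand side converges to $\int\chi\langle g,j\rangle\,d\nu$. Cylinder functions are dense in $L^2(\nu)$, and $\min h>0$ holds $\nu$-almost surely. Hence $g=0$. The Markov property of the closure follows from the chain rule for cylinder functions.

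\end{document}
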